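\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{tikz}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{defin*}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Handlebody Torelli groups of large genus are finitely presented}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} In 2016 G. Omori \cite{Om} showed that the conjugates of one bubble move generate the handlebody Torelli group, the group of mapping classes of a genus $g$ handlebody that act trivially on the homology of its boundary. That leaves open whether finitely many generators and relations suffice. Here it is shown that they do when $g \geq 9$. The argument starts from Scharlemann's factorization of a bubble move into two handle slides.
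\end{abstract}

\maketitle

Let $V$ be a handlebody of genus $g$, let $G$ be its group of orientation-preserving mapping classes, and let $N = N_g$ be the {\em handlebody Torelli group}, the kernel of the action of $G$ on $H_1(\partial V)$. The group $G$ is finitely presented \cite{Wa}. The quotient $Q = G/N$ is the stabilizer in $\Sp_{2g}(\Z)$ of the lattice of meridians, so $Q = \Sym \rtimes \GL_g(\Z)$, where $\Sym$ is the group of symmetric integer matrices \cite{Hi}.

A {\em bubble move} carries a solid torus summand of $V$ around a loop in the boundary of the rest. Omori \cite{Om} showed that, for $g \geq 3$, $N$ is the normal closure in $G$ of the move that carries one standard summand around the longitude of another. (He keeps a disk in $\partial V$ fixed; his group maps onto $N$.) Less is known about relations. Holden \cite{Ho} has studied cup products in $H^2(N;\mathbb{Q})$, but we know of no published proof that this space is finite dimensional. For related groups, Gaifullin \cite{Ga} has proved that the Torelli group of a surface has finitely generated homology in a stable range, and Ershov \cite{Er} that certain partial Torelli subgroups of $\Aut(F_n)$ are finitely presented. We prove that $N$ is finitely presented for every $g \geq 9$. The genera $3 \leq g \leq 8$ are not settled here.

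Scharlemann \cite{Sc} removed a bubble move from Powell's list of generators by writing it as the product of a handle slide and the conjugate of that slide by a flip of the bubble. Seen from one of the two handlebodies, the two feet of the bubble's handle make the same trip, one after the other. So, given the bubble move, either slide can stand in for the other, and we may use whichever commutes with the element at hand. This yields finitely many generators for $N$ (Lemmas \ref{lem:sigma1}--\ref{lem:gen}). The commuting of the two feet then controls the relations in the stabilizer of a disk (Lemma \ref{lem:stab}). A complex of homologous disks carries that control to $N$, one slide at a time (Lemmas \ref{lem:link}--\ref{lem:slide}), and an arithmetic argument passes from slides to all of $G$ (Lemmas \ref{lem:families}--\ref{lem:sln}).

The pairing of homologous curves with bounded generation is Gaifullin's \cite{Ga}, who applies it to homology groups. The treatment of homologous disks is modeled on the work of Bestvina--Bux--Margalit \cite{BBM}, Hatcher--Margalit \cite{HM} and Minahan \cite{Min} on curves. The use of $\Sigma$-invariants, with characters moved into general position, follows \cite{CEP} and \cite{Er}.

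\bigskip

Three kinds of known results will be used repeatedly. First, let $\chi \colon A \to \mathbb{R}$ be a nonzero homomorphism on a finitely generated group, and call $\chi(a)$ the {\em height} of $a$. Then $\chi \in \Sigma^1(A)$ if the vertices of height $\geq 0$ span a connected subgraph of the Cayley graph. For $A$ finitely presented, $\chi \in \Sigma^2(A)$ if in addition there is a $C$ so that every loop at heights $\geq 0$ contracts in the Cayley complex at heights $\geq -C$.
\begin{itemize}
\item[(S1)] A normal subgroup with abelian quotient is finitely generated (presented) if every $\chi$ vanishing on it lies in $\Sigma^1$ (in $\Sigma^2$) \cite{BNS, Re}.
\item[(S2)] $\chi \in \Sigma^1(A)$ in each of these cases \cite{BNS, St}: $\chi$ is nonzero on the center; $\chi$ is nonzero on both factors of a direct product; $\chi$ is pulled back from $\Sigma^1$ by a surjection with finitely generated kernel; $A$ is generated by finitely many subgroups, on each of which $\chi$ lies in $\Sigma^1$, and $\chi$ is nonzero on their pairwise intersections.
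\item[(S3)] On a product of two finitely presented groups, $\chi$ lies in $\Sigma^2$ if it is nonzero on one factor and lies in $\Sigma^1$ of the other \cite{Ge}.
\item[(S4)] On the fundamental group of a finite graph of groups, $\chi$ lies in $\Sigma^2$ if it lies in $\Sigma^2$ of each vertex group and in $\Sigma^1$ of each edge group \cite{Me}.
\end{itemize}

Second, let $Y$ be a genus $h$ handlebody with some disjoint disks, called {\em scars}, on its boundary. Arcs lie in $\partial Y$, and arcs and disks avoid the interiors of the scars. Hatcher and Wahl \cite[Sections 7 and 8]{HW} prove the following. In both statements objects are taken up to isotopy, and are allowed to meet at the base points.
\begin{itemize}
\item[(H1)] Fix a base point on the boundary of one scar, and $n$ other scars. The complex of systems of disjoint arcs from the base point to distinct scars among these $n$ is $(n-2)$-connected.
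\item[(H2)] Fix base points $x_0, x_1$ on the boundaries of the same or different scars. Consider pairs consisting of a disk and an arc from $x_0$ to $x_1$ crossing it once. The complex of systems of disjoint pairs whose disks together do not separate $Y$ is $(h-3)/2$-connected. So it is nonempty for $h \geq 1$, connected for $h \geq 3$ and simply connected for $h \geq 5$.
\end{itemize}

Third, let a finitely generated group $A$ act without inversions on a simply connected simplicial complex. Let $Z$ range over the connected invariant subcomplexes of the $2$-skeleton with finitely many orbits of cells. Let $A_Z$ be the extension of $A$ by $\pi_1(Z)$ formed by the lifts to the universal cover of $Z$. Then $A$ is the direct limit of the $A_Z$. Each $A_Z$ is the fundamental group of the graph of groups $Z^{(1)}/A$, modulo one relator $r_\tau$ for each orbit of triangles \cite{Br}. In the former group $r_\tau$ is the deck transformation given by $\partial\tau$, so it commutes with a copy of the pointwise stabilizer of $\tau$.

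\bigskip

We begin with the feet of one handle. Let $W$ be a handlebody of genus $h$ with two marked points $p, q$ on $S = \partial W$. Let $\Gamma_W$ be the group of mapping classes of $(W,p,q)$ that act trivially on $H_1(S)$. For an arc $\epsilon$ from $q$ to $p$, the formula $\delta(f) = [f(\epsilon) - \epsilon]$ defines a homomorphism $\delta \colon \Gamma_W \to H_1(S)$. Call its kernel $\Theta_W$. For $h \geq 2$ the Birman sequence gives
\[ 1 \to P \to \Gamma_W \to N_h \to 1, \qquad 1 \to K \to \Theta_W \to N_h \to 1. \]
Here $P$ is the pure $2$-strand braid group of $S$, which is finitely presented, and $K$ consists of the braids in which $p$ and $q$ trace homologous loops.

Let $c$ be an oriented nonseparating disk in $V$; the same letter will denote its boundary. Cut along $c$ and shrink the two scars to points, the {\em feet}. This gives such a $W$, with $h = g-1$. The stabilizer of $c$, modulo the twist $T_c$, is the mapping class group of $(W,p,q)$, and this identifies the stabilizer $N_c$ of $c$ in $N$ with $\Theta_W$. Let $B_c$ be the group generated by $T_c$ and all slides of the two feet, and put $K_c = B_c \cap N$. For $g \geq 3$ we have $K_c \cong K$. The image of $B_c$ in $Q$ is the group of all symplectic maps that fix $[c]$ and act trivially on $[c]^\perp/[c]$.

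\begin{lemma} \label{lem:sigma1} Let $h \geq 2$. For each nonzero $\mu \colon H_1(S) \to \mathbb{R}$, the character $\mu\delta$ lies in $\Sigma^1(P)$. Hence $K$ is finitely generated.
\end{lemma}

\begin{proof} Since $\Sp_{2h}(\Z)$ is Zariski dense, there is a standard system of generating loops $x_1, \dots, x_{2h}$ at $p$ with $\mu$ nonzero on each. Let $C_i$ be generated by the push of $p$ along $x_i$ and the pushes of $q$ in $S - x_i$. The first of these is central and has nonzero height. The $C_i$ generate $P$, because the pushes of $q$ are generated by loops that each cross only one $x_i$. The connected surface $S - (x_i \cup x_j)$ contains a parallel copy of some $x_k$, so $\mu\delta$ is nonzero on $C_i \cap C_j$. Apply (S2) and (S1).
\end{proof}

In Figure \ref{fig:feet} the curves $c_1, c_2, c_3$ are parallel in $S$, and the curve $b$ crosses each of them once. Let $\beta_p, \beta_q$ be the pushes of $p, q$ along $b_p, b_q$ in the direction shown. They commute, and Scharlemann's factorization says that $\nu = \beta_p\beta_q$ is a bubble move. Let $P^i$ be the group of braids in $S - c_i$.

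\begin{figure}[ht!]
\centering
\begin{tikzpicture}
\draw (0,0) -- (6,0) node[right]{$b$};
\draw[->] (0,.6) -- (6,.6) node[right]{$b_p$};
\draw[->] (0,-.6) -- (6,-.6) node[right]{$b_q$};
\draw (1,-1.3) -- (1,1.3) node[above]{$c_1$};
\draw (3,-1.3) -- (3,1.3) node[above]{$c_2$};
\draw (5,-1.3) -- (5,1.3) node[above]{$c_3$};
\fill (2,.6) circle (2pt) node[above]{$p$};
\fill (4,-.6) circle (2pt) node[below]{$q$};
\end{tikzpicture}
\caption{The move $\nu = \beta_p\beta_q$ carries $c_1$ to $c_3$}
\label{fig:feet}
\end{figure}

\begin{lemma} \label{lem:feet} For $h \geq 2$, the group $K$ is generated by $\nu$, $K \cap P^1$ and $K \cap P^2$.
\end{lemma}

\begin{proof} We first show that $L = \langle P^1, \nu \rangle$ contains $K$. Remove from $S$ a thin neighborhood of $c_1$ and the open annulus between $b_p$ and $b_q$. What remains is a surface $S_0$ of positive genus with one boundary circle, on which $p$ and $q$ lie. The group $P^0$ of braids in $S - (b \cup c_1)$ is generated by pushes of $p$ in $S_0$, pushes of $q$ in $S_0$, and the full twist along an arc of $\partial S_0$ from $p$ to $q$. The twist can be omitted: it is a commutator of pushes along two loops that cross exactly once, next to this arc. Let $\alpha_p, \alpha_q$ be the pushes along parallel copies of $c_1$. Adjoining the $\alpha$'s to $P^0$ gives $P^1$, adjoining the $\beta$'s gives the group $P^b$ of braids in $S - b$, and adjoining all four gives $P$.

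A push of $q$ in $S_0$ commutes with $\beta_p$. A push of $p$ in $S_0$ commutes with $\beta_q$, so conjugating it by $\beta_p^k$ is the same as conjugating it by $\nu^k$. Thus the group $L_0$ generated by $\nu$ and all the $\beta_p^k P^0 \beta_p^{-k}$ lies in $L$. It is normalized by both $\beta$'s, and $P^b = L_0\langle\beta_p\rangle$.

With $\alpha_p$ suitably oriented, $\alpha_p^{-1}\beta_p\alpha_p$ is the push along a loop that misses $b$, as one sees by sliding $b_p$ across $b$. Counting intersections with $c_1$ shows that it equals $\ell\beta_p$ for some $\ell \in L_0$. Hence $\beta_p\alpha_p\beta_p^{-1} = \alpha_p\ell$, and $\beta_p$ normalizes $\langle L_0, \alpha_p \rangle$. In the same way $\beta_q$, and therefore $\beta_p = \nu\beta_q^{-1}$, normalizes $\langle L_0, \alpha_q \rangle$. So $L$ is normal in $P$, with quotient generated by $\beta_p$. It follows that $L$ is the kernel of $x \mapsto \delta(x) \cdot c_1$, which contains $K$.

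Now let $K'$ be the group generated as in the statement. Let $D \subset P^1 \cap P^2$ consist of the pushes of $q$ outside the annulus between $c_1$ and $c_2$. Then $\delta(D) = [c_1]^\perp$, so $P^1 = (K \cap P^1)D$. Given $x \in D$, choose a push $y$ of $p$ outside the annulus between $c_2$ and $c_3$ with $\delta(y) = -\delta(x)$. Since $\nu^{-1}P^3\nu = P^1$, the three factors in
\[ x\nu x^{-1} = (xy) \cdot \nu \cdot (\nu^{-1}y^{-1}\nu x^{-1}) \]
lie in $K \cap P^2$, $\langle\nu\rangle$ and $K \cap P^1$. So $D$ normalizes $K'$, and $K'D$ is a group containing $L$. Therefore $K = K'(D \cap K) = K'$.
\end{proof}

\begin{lemma} \label{lem:gen} Let $g \geq 3$. For any system of $g$ disks cutting $V$ into a ball, $N$ is generated by the groups $K_c$ with $c$ in the system. Hence $N$ is finitely generated, and so is $\Theta_W$ when $h \geq 3$.
\end{lemma}

\begin{proof} Suppose that disks $c_0, c_1, c_2$ bound a pair of pants with connected complement in $\partial V$. We claim that $K_{c_0} \subset \langle K_{c_1}, K_{c_2} \rangle$.

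Let $V_1$ be $V$ cut along $c_1$, with the feet forgotten. Observe first that if $f \in N$ fixes $c_1$, and its image on $V_1$ lies in the group $K_{c_2}$ of $V_1$, then $f \in K_{c_1}K_{c_2}$. Indeed, perform the same braid of the feet of $c_2$ while avoiding the scars of $c_1$. This gives $f_2 \in B_{c_2}$, fixing $c_1$, with $\delta(f_2)$ a multiple of $[c_1]$. After correction by slides around a scar of $c_1$ and by a power of $T_{c_2}$, we have $f_2 \in K_{c_2}$. The images of $f$ and $f_2$ on $V_1$ differ by a power of $T_{c_2}$, which homology shows to be trivial. So $ff_2^{-1} \in K_{c_1}$.

Cutting along $c_0$ produces Figure \ref{fig:feet}. Since $c_0$ and $c_2$ are parallel in $V_1$, the observation applies to $K \cap P^1$, and symmetrically to $K \cap P^2$. It remains to treat $\nu$. A once-punctured torus containing the figure gives a genus $2$ surface $Y \subset \partial V$ whose boundary is a meridian. The bubble move $\nu$ is a product of opposite twists on two curves that bound a pair of pants with $\partial Y$. So it lies in the group that pushes $\partial Y$ around the closed genus $2$ surface. That group is generated by $T_{\partial Y}$ and by pushes along loops missing $c_1$ or missing $c_2$. Such a generator, fixing $c_1$ say, lies in $N$. On $V_1$ it becomes a push around a torus, hence a power of $T_{\partial Y}$, which lies in $K_{c_2}$. The observation applies again, and Lemma \ref{lem:feet} proves the claim.

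Any two systems as in the statement are related by disk slides. By the claim, the group generated by the $K_c$ does not depend on the system, so it is normal in $G$. It contains Omori's bubble move, so it is $N$. Now apply Lemma \ref{lem:sigma1}.
\end{proof}

\bigskip

To keep track of relations, write a finitely generated group as $H = F/R$, with $F$ free of finite rank. Call a subset of $R$ {\em small} if it lies in the normal closure of a finite subset of $R$. Thus $H$ is finitely presented exactly when $R$ is small. A {\em lift} is an endomorphism of $F$ that covers an automorphism of $H$. For a normal subgroup $M$, write $\phi \equiv \psi \bmod M$ if $\phi$ and $\psi$ agree as maps $F \to F/M$. This can be checked on generators, and it survives precomposition with any endomorphism.

\begin{defin*} Let a finitely generated group $A$ act on $H$. Choose a lift $\phi_s$ for each $s$ in a finite symmetric generating set, and let $\phi_w$ be the composite lift for a word $w$. The action is {\em tame} if $\{\phi_w(r)\}_w$ is small for each $r \in R$. Equivalently, each finite subset of $R$ lies in a small normal subgroup preserved by every $\phi_s$.
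\end{defin*}

For example, the action by inner automorphisms is tame.

\begin{lemma} \label{lem:tame}
\begin{enumerate}
\item Tameness does not depend on the choices, and passes to any finitely generated group whose image in $\Aut(H)$ lies in that of $A$.
\item If $H$ is obtained from an invariant finitely generated subgroup $H_0$ by adding finitely many generators and relations, and the action on $H_0$ is tame, then so is the action on $H$.
\item If $H$ is a direct limit of finitely generated groups with compatible tame actions, then the action on $H$ is tame.
\item If $A_1, A_2 \subset \Aut(H)$ are tame and $A_2$ normalizes $A_1$, then $A_1A_2$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof} A lift of any element of $A$ is congruent to some $\phi_w$ modulo finitely many relations, so it preserves every sufficiently large invariant $M$. This proves (1) for fixed $F$.

For (2), take $F = F_0 * F_1$ with $F_0$ mapping onto $H_0$, and take lifts that preserve $F_0$. If $M_0$ is a sufficiently large small invariant subgroup for $H_0$, then the normal closure of $M_0$ and the added relations is invariant.

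For (3), given $r \in R$, lift $F \to H$ to a term $H'$ of the system so that $r$ dies and each $\phi_s$ covers the action of $s$ on $H'$. These are finitely many conditions. Extend to a surjection $F' = F * F_1 \to H'$, and extend the lifts to $F'$. Then $\{\phi_w(r)\}$ is small for $H'$. A retraction $F' \to F$ over $H$ shows that it is small for $H$. The arguments for (2) and (3) also compare two presentations of $H$ with their free product, which completes (1).

For (4), given generators $a$ of $A_1$ and $s$ of $A_2$, write $as = sa^s$ with $a^s$ a word in the generators of $A_1$. Choose a small $A_1$-invariant $M_1$ that contains $r$ and satisfies $\phi_a\phi_s \equiv \phi_s\phi_{a^s} \bmod M_1$ for all $a,s$. By induction $\phi_w\phi_s \equiv \phi_s\phi_{w^s} \bmod M_1$ for every word $w$ in $A_1$. Choose a small $A_2$-invariant $M_2 \supset M_1$. By induction on length, every composite of the lifts is congruent mod $M_2$ to some $\phi_u\phi_w$, with $u$ a word in $A_2$ and $w$ a word in $A_1$. So it carries $r$ into $M_2$.
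\end{proof}

\begin{lemma} \label{lem:fp} If $g \geq 3$ and $G$ acts tamely on $N$, then $N$ is finitely presented.
\end{lemma}

\begin{proof} Write $N = F/R$. Let $\Phi \to G$ be a surjection from a free group of finite rank, and let $R_Q$ be the kernel of $\Phi \to Q$. It is normally generated by finitely many elements $r$. Choose $n_r \in F$ with the same image in $G$ as $r$. For a sufficiently large small invariant $M$, the group $\Phi$ acts on $\hat N = F/M$, and each $n_r^{-1}r \in \hat N \rtimes \Phi$ centralizes $\hat N$. So does the normal closure $C$ of these elements. Since $G$ is finitely presented, we may enlarge $M$ so that $(\hat N \rtimes \Phi)/C = G$.

Now $R/M = C \cap \hat N$ is central in $C$, with quotient the free group $R_Q$. So $C \cong R/M \times R_Q$, and
\[ 0 \to R/M \to C^{ab} \to R_Q^{ab} \to 0 \]
is an exact sequence of $Q$-modules. The middle term is finitely generated. The last term is finitely presented, because the arithmetic group $Q$ has type $FP_\infty$ \cite{BS}. So $R/M$ is a finitely generated module. By tameness $R$ is small.
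\end{proof}

\bigskip

The next goal is tameness on the stabilizer of a disk. It requires two more facts about $\Sigma^2$.

\begin{lemma} \label{lem:sigma2}
\begin{enumerate}
\item Suppose that $\chi \in \Sigma^2(A)$, that $\chi(r) = 0$, and that $r$ commutes with an element of nonzero height. Then $\chi \in \Sigma^2(A/\langle\!\langle r \rangle\!\rangle)$.
\item Let $P$ be a finitely presented normal subgroup of a finitely presented group $\Gamma$ with a character $\chi$. Suppose that $\Gamma$ is generated by $P$ and elements of height $0$, and that $\chi \in \Sigma^1(P)$. If the inclusion of $P$ factors through a finitely presented group $A$ with $\chi \in \Sigma^2(A)$, then $\chi \in \Sigma^2(\Gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof} (1) A based loop at heights $\geq 0$ in the quotient lifts to a path in $A$ that ends at a product of elements $ur^{\pm1}u^{-1}$. Multiplying $u$ by an element that commutes with $r$, we may assume $\chi(u) \geq 0$, so that $u$ is reached by a path at heights $\geq 0$. This gives a second path to the same point, at heights bounded below independently of the loop, whose image contracts using only $r$-cells. Since $\chi \in \Sigma^2(A)$, the two paths are homotopic at heights uniformly bounded below.

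(2) Generate $\Gamma$ by generators of $P$ and a finite set $Y$ of elements of height $0$. All homotopies below stay above one fixed height. The factorization through $A$ contracts any loop in a coset of $P$ that stays above a given fixed height.

Call a path {\em normal} if it is a word in $Y$ followed by a word in $P$, and stays at heights $\geq 0$. Since $\chi \in \Sigma^1(P)$, each element of height $\geq 0$ is reached by a normal path. Any path at heights $\geq 0$ can be normalized one letter at a time, without changing the word spelled by its $Y$-letters. Namely, move the new $Y$-letter to the left of the $P$-word, which lowers that word by a bounded amount. Then replace the $P$-word by one with the same ends at heights $\geq 0$.

It remains to contract a normal loop. Its $Y$-word is freely equal to a product of conjugates of the finitely many relators of $\Gamma/P$. Replace each relator by a fixed $P$-word at heights $\geq 0$, and normalize. The $Y$-letters now cancel freely, leaving a loop in $P$.
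\end{proof}

\begin{lemma} \label{lem:stab} Let $h \geq 5$. Then $P$ acts tamely on $\Theta_W$, and the inclusion $K \subset \Theta_W$ factors through a finitely presented group.
\end{lemma}

\begin{proof} Let $\mathcal{S}$ be the poset of disks that separate $p$ from $q$ and leave positive genus on both sides, ordered by inclusion of $p$-sides. We check that $\mathcal{S}$ is simply connected. Use (H2) with both base points on a scar at $p$. A neighborhood of a simplex of dimension at most $2$ is the $p$-side of a member of $\mathcal{S}$. So the $2$-skeleton of that complex, which is simply connected, maps to $\mathcal{S}$. Given a path $d_0, d_1, \dots$ in $\mathcal{S}$, choose a vertex $y_i$ on the $p$-side of both $d_i$ and $d_{i+1}$. Choose $d_i^+ \geq d_i$ with $p$-side of genus at least $3$, and join $y_{i-1}$ to $y_i$ on that side. The part of $\mathcal{S}$ below $d_i^+$ is a cone, so every loop in $\mathcal{S}$ is homotopic to the image of a loop. Connectivity is clear in the same way.

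The stabilizer in $P$ of a simplex of $\mathcal{S}$ is $\pi_1(S') \times \pi_1(S'')$, where $S'$ and $S''$ are the boundary surfaces of the pieces containing $p$ and $q$. Since $P$ is finitely presented, $P_Z \to P$ splits for some $Z \subset \mathcal{S}$. Only finitely many splittings of $H_1(S)$ come from vertices of $Z$. Call $\mu \colon H_1(S) \to \mathbb{R}$ {\em generic} for $Z$ if it is nonzero on both summands of each. This is an open condition.

Enlarge each vertex group of $P_Z$ as follows. One side, say $S''$, has genus at least $2$. Replace $\pi_1(S'')$ by the group that braids both $q$ and the boundary circle of $S''$ around the closed surface obtained from $S''$. This group lies in $\Gamma_W$, commutes with $\pi_1(S')$, and is an extension of a $2$-strand braid group by $\Z$. Keep the same edge groups and relators $r_\tau$, and call the resulting finitely presented group $A$. The inclusion $P \subset \Gamma_W$ factors through $A$.

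Let $\mu$ be generic. Then $\mu\delta$ lies in $\Sigma^2$ of the new vertex groups, by Lemma \ref{lem:sigma1}, (S2) and (S3). It lies in $\Sigma^1$ of the edge groups, and it is nonzero on the stabilizers of triangles. By (S4) and Lemma \ref{lem:sigma2}(1), $\mu\delta \in \Sigma^2(A)$.

Every nonzero $\mu$ is generic for some translate of $Z$ by a mapping class of $(W,p,q)$. Indeed, each summand in question contains a nonzero meridian class, and also a class that survives in $H_1(W)$. Either $\mu$ is nonzero on the lattice of meridians, or it factors through $H_1(W)$. On both lattices the mapping classes induce all of $\GL_h(\Z)$, and Zariski density applies. By compactness of the sphere of characters, finitely many groups $A$ serve for all $\mu$.

Generate $\Gamma_W$ by generators of $P$ and finitely many elements of $\Theta_W$, using Lemma \ref{lem:gen}. On these generators impose enough of its relations, finitely many, to obtain a group $\hat\Gamma$ with two properties. It contains $P$ as a normal subgroup, and each $A \to \Gamma_W$ lifts to $\hat\Gamma$ in a way that induces the inclusion of $P$. By Lemma \ref{lem:sigma2}(2) and (S1), the kernel $\hat\Theta$ of $\delta$ on $\hat\Gamma$ is finitely presented. It contains $K$ and maps onto $\Theta_W$.

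The kernel of $\hat\Gamma \to \Gamma_W$ meets $P$ trivially, so it commutes with $P$. Hence $P$ acts on each quotient of $\hat\Theta$ by finitely many elements of this kernel. These quotients are finitely presented and have direct limit $\Theta_W$, so the action is tame.
\end{proof}

\bigskip

From now on $g \geq 9$. Fix a nonseparating disk $c$, with class $\lambda$. Let $X$ be the complex whose simplices are systems of disjoint, non-parallel disks of class $\lambda$. To show that $X$ is simply connected, we compare it with the poset $\cM$ of all disk systems $\Delta$ for which
\[ \lambda = \sum_{D \in \Delta} k_D[D] \]
has a real solution. The {\em weight} of $\Delta$ is the minimum of $\sum |k_D|$. The minimizers form a convex polytope, and no two have opposite signs on a disk. Let $\Delta^0$ be the union of their supports, oriented so that they are nonnegative. Call $\Delta$ {\em level} if $\Delta = \Delta^0$.

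A level system cuts $V$ into {\em regions}. The normal orientations divide the scars of a region into {\em in-scars} and {\em out-scars}. The linear relations among the classes $[D]$ are spanned by the boundaries of the regions. Some minimizer is strictly positive, so each region has equally many scars of the two kinds, say $m$ of each, and every nonnegative solution is a minimizer. The faces of the polytope correspond to the level subsystems of the same weight. Those with one region are its {\em vertices}, and those with two are its {\em edges}. The classes in a vertex are part of a basis, so weights are integers. Weight $1$ means that the system contains a disk of class $\lambda$. If the weight exceeds $1$ then some region has $m \geq 2$, since otherwise all the disks would be homologous and $\lambda$ would not be primitive.

Let $\cM_w$ consist of the systems of weight at most $w$. Fix $w \geq 2$ and a local system $E$ on $\cM_{w-1}$, that is, sets $E(\Delta)$ with compatible bijections for inclusions. For $\Delta$ level of weight $w$, let $\cD(\Delta)$ consist of the systems of smaller weight that contain $\Delta$.

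An {\em in-arc} joins two different in-scars of a region. An {\em in-cluster} is a piece cut from a region by one disk, containing at least two in-scars and no other scars. Adding that disk to $\Delta$ lowers the weight. Out-arcs and out-clusters are defined likewise. An arc $\alpha$ of either kind, with its two scars, has a neighborhood that is a cluster, cut off by a disk $d_\alpha$. Put $E(\alpha) = E(\Delta \cup d_\alpha)$. If $\Delta' \in \cD(\Delta)$ and $\alpha$ misses $\Delta' - \Delta$, identify $E(\alpha)$ with $E(\Delta')$ through $\Delta' \cup d_\alpha$. If an in-arc $\alpha$ misses an out-arc $\beta$, identify $E(\alpha)$ with $E(\beta)$ through $\Delta \cup d_\alpha \cup d_\beta$. We need three observations.

\smallskip
(A) {\em If $\alpha$ and $\beta$ miss each other and $\Delta' - \Delta$, these three identifications commute.} All of them take place inside $\Delta' \cup d_\alpha \cup d_\beta$.

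\smallskip
(B) {\em Suppose a handlebody has $m \geq 3$ in-scars, or has two in-scars and genus at least $3$; its other scars are arbitrary. Then any two in-arcs are joined by a chain in which consecutive arcs lie in a common in-cluster. The clusters have genus $0$ in the first case and genus $2$ in the second.} The same holds for out-arcs.

For $m \geq 3$, use (H1) for arcs from the first in-scar to the others. Any other in-arc forms a tree with one of these. For $m = 2$, use (H2) with a base point on each in-scar. Every in-arc has a dual disk, since pushing a scar is transitive on in-arcs. Cutting an edge of that complex along its two disks leaves two trees. Join them by an arc, and a neighborhood is the required cluster.

\smallskip
(C) Let $\Delta' \supset \Delta$, and let $\Omega$ be a union of regions of $\Delta'$. Let $\Delta_\Omega$ consist of $\Delta$ and the disks of $\Delta' - \Delta$ that have $\Omega$ on exactly one side. Put
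\[ f(\Omega) = |\Delta_\Omega - \Delta| + \#\{\text{out-scars in } \Omega\} - \#\{\text{in-scars in } \Omega\}, \]
where only scars of $\Delta$ are counted. Call $\Omega$ a {\em drain} if $f(\Omega) < 0$. {\em Each $\Delta' \in \cD(\Delta)$ has a drain. If $\Omega$ and $\Omega'$ are drains, so is their union or their intersection. For a drain $\Omega$ we have $\Delta_\Omega \in \cD(\Delta)$, and there are an in-arc in $\Omega$ and an out-arc outside $\Omega$ that both miss $\Delta_\Omega - \Delta$.}

To see this, note that $f(\Omega)$ is the derivative of $\sum|k_D|$, at a positive minimizer for $\Delta$, in the direction $\partial\Omega$. The derivative in a direction $\sum t_Y\partial Y$ is the integral of $f$ over the superlevel sets of $t$. So drains exist by convexity. The second claim follows from $f(\Omega \cup \Omega') + f(\Omega \cap \Omega') \leq f(\Omega) + f(\Omega')$. Finally, some region of $\Delta_\Omega$ in $\Omega$ has more in-scars than other scars. It has at least two in-scars, because no disk of $\Delta$ is null-homologous. The count outside $\Omega$ is symmetric.

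\smallskip
In particular, each member of $\cD(\Delta)$ is connected within $\cD(\Delta)$ to some $\Delta \cup d_\alpha$ with $\alpha$ an in-arc.

\begin{lemma} \label{lem:link} If $\Delta$ is a vertex of weight $w$, then $\cD(\Delta)$ is connected and $E$ is trivial on it.
\end{lemma}

\begin{proof} The single region $Y$ has $m \geq 2$ and genus $g - m$, so (B) and (C) give connectivity. If $m \geq 4$, let $\mathcal{Y}$ be the complex (H1) of arcs from the first in-scar to the others. If $m \leq 3$, let $\mathcal{Y}$ be the complex (H2) with base points on two different in-scars. In both cases $\mathcal{Y}$ is simply connected, and each vertex determines an in-arc. Cutting $Y$ along a simplex, and fusing the scars joined by its arcs, leaves a handlebody with the same out-scars.

Given an edge of $\mathcal{Y}$, with arcs $\alpha$ and $\alpha'$, identify $E(\alpha)$ with $E(\alpha')$ through an out-arc $\beta$ that misses the edge. This does not depend on $\beta$. Indeed, (B) applies to the cut handlebody, so we need only compare two out-arcs in a common out-cluster, cut off by a disk $d$ that misses the edge. By (A), both give the identification through $E(\Delta \cup d)$. Each triangle of $\mathcal{Y}$ misses some out-arc. So we have a local system on $\mathcal{Y}$, and any value at one vertex extends to a section $s$.

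For an out-arc $\beta$, the complex $\mathcal{Y}$ formed in the complement of $\beta$ is connected. So $s$ determines an element $s(\beta) \in E(\beta)$.

For any in-arc $\alpha$, all out-arcs $\beta$ that miss $\alpha$ carry $s(\beta)$ to the same element $s(\alpha) \in E(\alpha)$. By (B) it suffices to compare two out-arcs in an out-cluster that misses $\alpha$. The other side of its disk $d$ contains a vertex of $\mathcal{Y}$. So by (A) the two values agree in $E(\Delta \cup d)$, hence in $E(\alpha)$.

Finally let $\Delta' \in \cD(\Delta)$. Choose a drain $\Omega$ and an in-arc $\alpha$ as in (C), and carry $s(\alpha)$ to $E(\Delta_\Omega)$ and then to $E(\Delta')$. The out-arc in (C) shows that the result does not depend on $\alpha$. For nested drains the same $\alpha$ serves for both, so by (C) the result does not depend on $\Omega$. A drain for $\Delta'$ is a drain for any larger system. So these values form a section of $E$ over $\cD(\Delta)$, with any prescribed value at one point.
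\end{proof}

\begin{lemma} \label{lem:X} The complex $X$ is connected and simply connected.
\end{lemma}

\begin{proof} First, $\cM$ is contractible, by a surgery argument like that of \cite{Mc}. Take a finite subposet, and put the boundaries of its disks and of $c$ in minimal position. Lift to the boundary of the universal cover of $V$, a planar surface. If some disk meets $c$, choose a minimal subarc of a lift of $c$ with both ends on one lift of one disk $D$. By planarity, its interior meets no lift of $D$ or of a disk disjoint from $D$. Surgery along this arc gives disks $D_1, D_2$, whose classes add up to $[D]$ and which together meet $c$ fewer times than $D$ does. Add those that are essential to each system containing $D$, and then delete $D$. This is a homotopy in $\cM$. Eventually all systems miss $c$, and then $\Delta \subset \Delta \cup c \supset c$ contracts the subposet.

The poset $\cM_1$ deformation retracts to the face poset of $X$. So it suffices to extend each local system $E$ from $\cM_{w-1}$ to $\cM_w$. Replacing each $\Delta$ of weight $w$ by $\Delta^0$ preserves order, so we need only extend $E$ over level systems. For such a $\Delta$, choose a vertex $v$ of its polytope. Define $E(\Delta)$ to be the set of restrictions to $\cD(\Delta)$ of the sections over $\cD(v)$. Since $\cD(\Delta)$ is nonempty, Lemma \ref{lem:link} shows that restriction and evaluation are bijections, provided this set does not depend on $v$.

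It is enough to check this when $\Delta$ is an edge, and it is clear if $\cD(\Delta)$ is connected. If both regions have $m \geq 2$, then in-arcs in different regions are disjoint, and $\cD(\Delta)$ is connected. It is also connected if (B) applies to the only region with $m \geq 2$.

In the remaining case one region has $m = 2$ and genus $h \leq 2$, and the other has $m = 1$ and genus $g - 2 - h$. Choose a disk $d$ that separates the two scars of the second region and leaves genus at least $3 - h$ on each side. The polytope of $\Delta \cup d$ is a triangle, and (B) applies to its other two edges. So its three vertices give the same sections over $\cD(\Delta \cup d)$. Each component of $\cD(\Delta)$ contains some $\Delta \cup d_\alpha \cup d$. So the two ends of $\Delta$ give the same sections over $\cD(\Delta)$.
\end{proof}

\begin{lemma} \label{lem:slide} Every element $f$ of $B_c$ acts tamely on $N$.
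\end{lemma}

\begin{proof} The stabilizer of $c$ in $G$ maps onto the stabilizer of $\lambda$ in $Q$, so $N$ is transitive on the vertices of $X$. A simplex of $X$ cuts $V$ into a cycle of pieces, each of positive genus and with two scars. The action of $N$ has no inversions, since it cannot exchange two pieces. Slides of scars within the pieces, together with a twist, realize the whole image of $B_c$ in $Q$ while fixing the simplex. So $f$ preserves every $N$-orbit of simplices. It therefore acts compatibly on the groups $N_Z$, preserving the vertex group $N_c$. On $N_c$ it is tame by Lemma \ref{lem:stab}. By Lemma \ref{lem:tame}(2) and (3), it suffices to show that, for arbitrarily large $Z$, the group $N_Z$ is obtained from $N_c$ by adding finitely many generators and relations.

The stabilizer $N_e$ of an edge with pieces $W$ and $W'$ is an extension of $\Theta_W \times \Theta_{W'}$ by a cyclic group of twists. Call $e$ {\em good} if both pieces have genus at least $3$. Then $N_e$ is finitely generated by Lemma \ref{lem:gen}, so $e$ contributes finitely many relations.

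If $e$ is not good, then $W$, say, has genus at most $2$, and $W'$ has genus at least $6$. Cut $W'$ between its scars into two pieces of genus at least $3$. This gives a triangle $\tau$ whose other two edges are good, and we may assume that $Z$ contains such a triangle for each edge that is not good. Elements supported in $W$ fix $\tau$, and $\Theta_{W'}$ is finitely generated. So $N_e$ is generated by $N_\tau$ and finitely many other elements. For an element of $N_\tau$, the relation that identifies its two copies across $e$ follows from $r_\tau$ and the relations across the other two edges. So $e$ too requires only finitely many relations.
\end{proof}

\bigskip

Call a finitely generated subgroup of $Q$ {\em tame} if its preimage in $G$ acts tamely on $N$. Let $E_{ij} \subset \GL_g(\Z) \subset Q$ be the elementary subgroups. Each $E_{ij}$, and each standard generator of $\Sym$, lies in the image of some $B_c$. So Lemmas \ref{lem:slide} and \ref{lem:tame}(4) give:
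\begin{itemize}
\item[(U)] For any ordering of the basis, the group generated by $\Sym$ and the upper unitriangular matrices is tame.
\end{itemize}

To combine such groups we need to handle infinitely many elements at once. Write $N = F/R$ and let $J$ be any index set. A family $(\phi_i)_{i \in J}$ of lifts is {\em uniform} if $\{\phi_i(r)\}_i$ is small for each $r \in R$. Two families are {\em close} if they are termwise congruent modulo a single small normal subgroup. Uniform families up to closeness form a monoid under termwise composition. Let $\mathcal{A}$ be its group of units, and let $\mathcal{O}$ be the quotient of $\mathcal{A}$ by the families of inner automorphisms.

The group $\mathcal{A}$ acts on the quotient $\mathcal{N}$ of $F^J$ by the families that form small subsets of $R$. Constant families give homomorphisms $G \to \mathcal{A}$, $Q \to \mathcal{O}$ and $N \to \mathcal{N}$. An element of $\mathcal{A}$ that fixes the image of $N$ is trivial, by the definition of closeness.

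\begin{lemma} \label{lem:families}
\begin{enumerate}
\item There are homomorphisms $\iota \colon A^J \to \mathcal{A}$ for each finitely presented group $A$ acting tamely on $N$, and $\sigma \colon A^J \to \mathcal{O}$ for each finitely presented tame $A \subset Q$. They are compatible with homomorphisms between such groups, with each other, and with the maps on constant families.
\item Let $D \subset N$ be finitely generated, and suppose its inclusion factors through a finitely presented group. Then there is a homomorphism $j \colon D^J \to \mathcal{N}$ extending the map on constant families, such that $\iota(\mathbf{a})j(\mathbf{d}) = j(\mathbf{a} \cdot \mathbf{d})$ for every $A$ as in (1) that preserves $D$.
\item Let $A \subset Q$ be finitely generated. Suppose $(\psi_a)_{a \in A}$ is a uniform family of lifts of the elements of $A$. Suppose that, for each generator $s$, the families $(\psi_a\phi_s)_a$ and $(\psi_{as})_a$ are close up to inner automorphisms. Then $A$ is tame. In particular, finite subgroups are tame.
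\end{enumerate}
\end{lemma}

\begin{proof} In (1), for a sufficiently large small invariant $M$, the lifts satisfy the relations of $A$ on $F/M$, exactly or up to inner automorphisms. So $(\phi_{w_i})$ represents a well defined element when $w_i$ is any word for $a_i$. Each compatibility is checked on finitely many generators, and so holds after $M$ is enlarged.

In (2), the inclusion lifts to some $F/M$. After $M$ is enlarged, any two lifts agree, and the lift is equivariant, again by a check on generators.

In (3), we may take $\psi_1$ to be the identity. Let $M$ be a small normal subgroup giving all the assumed congruences. By induction on length, each $\phi_w$ is congruent mod $M$ to some $\psi_a$ followed by an inner automorphism. So $\{\phi_w(r)\}$ is small.
\end{proof}

Let $\mathcal{E} \subset \mathcal{O}$ be generated by $\sigma(\Sym^J)$ and the $\sigma(E_{ij}^J)$. Each group in (U) is an ordered product of $\Sym$ and elementary subgroups, so $\sigma$ carries its families into $\mathcal{E}$. The next two proofs adapt the standard argument that $K_2$ is central \cite[\S 5]{Mil}.

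\begin{lemma} \label{lem:sl2} Each coordinate subgroup $\SL_2(\Z) \subset \GL_g(\Z)$ is tame, and $\sigma$ carries $\SL_2(\Z)^J$ into $\mathcal{E}$.
\end{lemma}

\begin{proof} Write $V = \Sigma \times I$, where $\Sigma$ has genus $3$ and boundary circles $\partial_0, \dots, \partial_{g-6}$. Let $\Sigma_0 \subset \Sigma$ have genus $3$ and one boundary circle. Arrange that a symplectic basis of $H_1(\Sigma_0)$, followed by $\partial_1, \dots, \partial_{g-6}$, is the standard basis of $H_1(V)$ in some order, beginning with the two given coordinates.

The mapping class group $G_0$ of $\Sigma_0$ acts on $V$, with image $Q_0 \cong \Sp_6(\Z)$ in $Q$. The kernel of $G_0 \to Q_0$ is the Torelli group of $\Sigma_0$, which is finitely generated \cite{Jo}. By Tavgen's theorem \cite{Ta}, $Q_0 = \langle t_1 \rangle \cdots \langle t_n \rangle$ for some root elements $t_k$. Each $t_k$ is tame by (U).

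We claim that a finite product of families of powers of root elements that is trivial in $Q_0^J$ is trivial in $\mathcal{O}$. Lift the root elements to $G_0$. The product then lies termwise in the Torelli group of $\Sigma_0$, so it can be cancelled by a family of words in generators of that group. The class in $\mathcal{O}$ is therefore represented by
\[ \zeta = \iota(\mathbf{a}_1) \cdots \iota(\mathbf{a}_l), \]
where $\mathbf{a}_k \in A_k^J$, each $A_k$ is a free group of finite rank that maps to $G_0$ and acts tamely, and the product of the $\mathbf{a}_k$ is trivial in $G_0^J$.

Choose disjoint arcs $\epsilon_i$ from $\partial_i$ to $\partial_0$ outside $\Sigma_0$, for $1 \leq i \leq g-6$. Then $G_0$ fixes each disk $c_i = \epsilon_i \times I$ and preserves $K_{c_i}$. By Lemmas \ref{lem:sigma1}, \ref{lem:stab} and \ref{lem:families}(2), $\zeta$ fixes the image of $K_{c_i}$ in $\mathcal{N}$.

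Let $B$ be the group of mapping classes of $\Sigma$ that push $\partial_1$ around the rest of the surface. It is the product of $\Z$ with a free group of finite rank, and $G_0$ normalizes it. It acts on $H_1(V)$ by adding multiples of $[\partial_1]$, so it is tame by (U). Each $B \rtimes A_k$ is then finitely presented and tame. Lemma \ref{lem:families}(1), applied to these groups, shows that $\zeta$ commutes with the image of $B$.

So $\zeta$ fixes the image of $K_c$ for every $c$ in the $B$-orbit of $c_1$. This orbit contains $\epsilon \times I$ for every arc $\epsilon$ from $\partial_1$ to $\partial_0$. Seven such arcs, together with $\epsilon_2, \dots, \epsilon_{g-6}$, cut $\Sigma$ into a disk. By Lemma \ref{lem:gen}, $\zeta$ fixes the image of $N$. So $\zeta = 1$, which proves the claim.

Now factor each $a \in Q_0$ as $t_1^{k_1} \cdots t_n^{k_n}$, and let $\psi_a$ be the corresponding lift. The claim, with index set $Q_0$, gives the hypothesis of Lemma \ref{lem:families}(3). So $Q_0$ is tame, and the factorization shows that $\sigma(Q_0^J) \subset \mathcal{E}$. The given $\SL_2(\Z)$ lies in $Q_0\Sym$, which is tame by Lemma \ref{lem:tame}(4).
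\end{proof}

\begin{lemma} \label{lem:sln} For $2 \leq n \leq g$, the coordinate subgroups $\SL_n(\Z) \subset \GL_g(\Z)$ are tame.
\end{lemma}

\begin{proof} Induct on $n$, starting from Lemma \ref{lem:sl2}. Let $n \geq 3$, and let $\Pi_1, \Pi_2 \subset \SL_n(\Z)$ be the stabilizers of the first coordinate line $L$ and of the first coordinate plane. They are built from unipotent groups, smaller special linear groups and sign matrices. So they are tame by Lemma \ref{lem:tame}(4). They and their intersection are finitely presented.

Each $a \in \SL_n(\Z)$ factors as $xyz$ with $x, z \in \Pi_1$ and $y \in \Pi_2$: choose $x$ to carry the coordinate plane to a plane containing $L$ and $aL$. If $aL \neq L$ this plane is unique, so the factorization is unique up to passing elements of $\Pi_1 \cap \Pi_2$ between adjacent factors. If $aL = L$, all three factors lie in $\Pi_1$. Hence
\[ \sigma(\mathbf{a}) = \sigma(\mathbf{x})\sigma(\mathbf{y})\sigma(\mathbf{z}) \]
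is a well defined function $\SL_n(\Z)^J \to \mathcal{O}$. It extends $\sigma$ on both $\Pi_k^J$, respects inverses, and respects multiplication by $\Pi_1^J$ on either side. By Lemma \ref{lem:families}(3) it suffices to show that it is a homomorphism for every $J$, that is, that
\[ \gamma(\mathbf{a}_1, \mathbf{a}_2, \mathbf{a}_3) = \sigma(\mathbf{a}_1^{-1}\mathbf{a}_2)\,\sigma(\mathbf{a}_2^{-1}\mathbf{a}_3)\,\sigma(\mathbf{a}_3^{-1}\mathbf{a}_1) \]
is always trivial. Up to conjugacy, $\gamma$ depends only on the triples of lines $a_kL$, each triple taken modulo $\SL_n(\Z)$. Three lines can be moved into the first three coordinates, so we may assume $n = 3$.

Then $\gamma$ commutes with $\mathcal{E}$. To see this, let $U$ be $\Sym$, or the group generated by the $E_{ij}$ with $i \leq 3 < j$, or the group generated by the $E_{ij}$ with $j \leq 3 < i$. Each $U\Pi_k$ is tame and finitely presented. The factors of $\gamma$ come from the $\Pi_k^J$ and have trivial product, so $\gamma$ commutes with $\sigma(U^J)$. These three groups generate $\mathcal{E}$, by the commutator relations in the groups (U). By Lemma \ref{lem:sl2}, $\mathcal{E}$ contains each $\sigma(\Pi_k^J)$, and so contains every value of $\sigma$ on $\SL_3(\Z)^J$.

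Thus $\gamma$ is a function of the triples of lines, and cancellation gives
\[ \gamma(L_1,L_2,L_3) = \gamma(L_0,L_1,L_2)\,\gamma(L_0,L_2,L_3)\,\gamma(L_0,L_3,L_1). \]
Take $J$ to be the set of all triples $T$ of lines in $\Z^3$, and represent $\gamma$ by a family of lifts $(\gamma_T)$. Let $d(T)$ be the absolute value of the determinant of primitive vectors on the three lines. On the triples with $d = 0$ the family is trivial in $\mathcal{O}$, since these can be computed in $\Pi_2$. It is also trivial on the triples with $d = 1$, since they form one orbit and constant families multiply correctly.

When $d(T) > 1$, follow Ash and Rudolph \cite{AR}: let $L_0$ pass through a nonzero lattice point of the half-open parallelepiped spanned by the three vectors. The triples $T_1, T_2, T_3$ on the right of the displayed identity then have smaller $d$. So there is a single small normal subgroup $M$ such that, modulo $M$ and inner automorphisms,
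\[ \gamma_T \equiv 1 \ \text{ if } d(T) \leq 1, \qquad \gamma_T \equiv \gamma_{T_1}\gamma_{T_2}\gamma_{T_3} \ \text{ if } d(T) > 1. \]
A composite of endomorphisms that are inner mod $M$ is inner mod $M$. By induction on $d(T)$, every $\gamma_T$ is inner mod this same $M$. So $\gamma$ is trivial for this index set. Any other family of triples is obtained from this one by reindexing.
\end{proof}

\begin{thm} For $g \geq 9$, the handlebody Torelli group $N_g$ is finitely presented. So are the kernel of the action of $G$ on $H_1(V)$, and the versions of both groups with a marked point or a fixed disk in $\partial V$. In particular, all these groups have finitely generated second integral homology.
\end{thm}

\begin{proof} The group $Q$ is built from $\Sym$, $\SL_g(\Z)$ and a group of order $2$, each normalized by those that follow it. These are tame by (U), Lemma \ref{lem:sln} and Lemma \ref{lem:families}(3). By Lemma \ref{lem:tame}(4), $G$ acts tamely on $N$. By Lemma \ref{lem:fp}, $N$ is finitely presented.

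The kernel of the action on $H_1(V)$ is an extension of the finitely generated abelian group $\Sym$ by $N$. Marking a point or fixing a disk extends either group by the fundamental group of $\partial V$ or of its unit tangent bundle. An extension of one finitely presented group by another is finitely presented.
\end{proof}

\end{document}
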